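\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\bom}{\overline{\Omega}}
\newcommand{\na}{\nabla}
\newcommand{\io}{\int_\Omega}
\newcommand{\ii}{\int_I}
\newcommand{\tm}{T_{\max}}
\newcommand{\F}{\mathcal{F}}
\allowdisplaybreaks

\begin{document}
\title{Finite-time blow-up in the fully parabolic Keller--Segel system\\ with logarithmic sensitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In a ball $\Om\subset\R^n$ with $n\ge 3$, we study the Neumann problem for
\[
 \begin{cases}
 u_t=\Delta u-\na\cdot\big(uS(v)\na v\big),\\
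 \tau v_t=\Delta v-v+u,
 \end{cases}
\]
where $\tau>0$ is arbitrary and the prototype for $S$ is the logarithmic sensitivity
\[
 S(\xi)=\frac{\chi}{\xi},\qquad \xi>0.
\]
We find $\chi_\star=\chi_\star(n,\tau)$ such that for every $\chi\ge\chi_\star$ and every prescribed mass, some smooth positive radial initial data lead to blow-up in finite time. This behavior persists under small radial perturbations of the data. The same holds for $S(\xi)=\chi\xi^{-\alpha}$ with any $\alpha\in(0,1)$ and any $\chi>0$. The proof replaces the Lyapunov functional of the classical Keller--Segel system by a quasi-energy, in which a logarithmic entropy cancels the cross-diffusive term and bounded concave functionals of the signal absorb the remainders.
\end{abstract}

\section{Introduction}

Cells often respond to relative rather than absolute changes in the concentration of a chemical signal. In the framework of Keller and Segel (\cite{KS1}, \cite{KS2}), a population of density $u=u(x,t)$ which produces its own attractant $v=v(x,t)$ is described by
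\begin{equation}\label{ks}
 \begin{cases}
 u_t=\Delta u-\na\cdot\big(uS(v)\na v\big),\\
 \tau v_t=\Delta v-v+u,
 \end{cases}
\end{equation}
and a response according to the Weber--Fechner law corresponds to
\begin{equation}\label{log}
 S(\xi)=\frac{\chi}{\xi},\qquad \xi>0,
\end{equation}
with a parameter $\chi>0$.

For constant $S$, solutions of (\ref{ks}) may blow up in finite time, both in the plane (\cite{HV}) and in dimensions $n\ge3$ (\cite{win2013}). The argument in \cite{win2013}, like those for quasilinear variants in \cite{CL} and \cite{CS}, rests on the Lyapunov functional of the system (\cite{NSY}). No such functional is known for (\ref{log}) when $\chi$ is large.

The literature on (\ref{ks})--(\ref{log}) has accordingly concentrated on global existence. If $\tau=1$ and $\chi<\sqrt{2/n}$, then all classical solutions are global (\cite{win2011}) and bounded (\cite{fujie}); see \cite{lankeit} for a slightly larger range in the plane. For sufficiently small $\tau$, boundedness is known up to $\chi<\frac{n}{n-2}$ (\cite{FS}). Global weak or generalized solutions exist for larger $\chi$ (\cite{win2011}, \cite{LW}), and in the radial setting for all $\chi$ (\cite{SW}), but these results leave open whether singularities occur. According to the recent preprint \cite{le}, when $n=3$ any enhancement of diffusion of porous medium type yields bounded solutions for all $\chi>0$.

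Blow-up has been found in a simplified model. For $\tau=0$, Nagai and Senba \cite{NS} obtained exploding radial solutions when $n\ge3$ and $\chi>\frac{2n}{n-2}$. For the fully parabolic system, \cite{win2022} shows that solutions can exceed any prescribed bound when a parameter is close to a singular limit, which does not decide whether any individual solution is unbounded. To our knowledge it has remained open whether (\ref{ks})--(\ref{log}) has a solution that blows up, for any $\tau>0$, any $\chi$ and any $n$ (cf.~also the survey \cite{BBTW}).

\medskip\noindent
{\bf Main results.}\quad
We answer this question for all $n\ge3$ and all $\tau>0$. In $\Om=B_R(0)\subset\R^n$ we consider
\begin{equation}\label{0}
 \begin{cases}
 u_t=\Delta u-\na\cdot\big(uS(v)\na v\big), & x\in\Om,\ t>0,\\
 \tau v_t=\Delta v-v+u, & x\in\Om,\ t>0,\\
 \partial_\nu u=\partial_\nu v=0, & x\in\partial\Om,\ t>0,\\
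 u(x,0)=u_0(x),\quad v(x,0)=v_0(x), & x\in\Om,
 \end{cases}
\end{equation}
where
\begin{equation}\label{init}
 u_0\in C^0(\bom)\ \text{ and }\ v_0\in W^{1,\infty}(\Om)\ \text{ are radially symmetric and positive in }\bom .
\end{equation}
We say that the solution \emph{blows up} if its maximal existence time $\tm$ is finite. In that case $\limsup_{t\nearrow\tm}\|u(\cdot,t)\|_{L^\infty(\Om)}=\infty$ (Lemma \ref{lem_loc}).

Our approach resembles an idea which Winkler \cite{source} used to construct global solutions of a degenerate migration-consumption model. There the logarithmic entropy is combined with a multiple of a bounded functional $\io u\phi(v)$, with $\phi$ concave near the origin, so that an otherwise uncontrollable cross term is neutralized. The combination is not monotone, but its remainders can be estimated through weighted integrals of $|\na v|^4$. We use a combination of this kind to prove blow-up. For (\ref{log}), writing $J=\na u-\chi\frac uv\na v$, we have
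\[
 \frac{d}{dt}\Big\{\frac12\io|\na v|^2+\frac12\io v^2-\io uv\Big\}+\tau\io v_t^2=\io J\cdot\na v
\]
and
\[
 \frac1\chi\frac{d}{dt}\io v(u\ln u-u)+\frac1\chi\io\frac vu|J|^2
 =-\io J\cdot\na v+\frac1\chi\io\big\{(u\ln u-u)v_t-\ln u\ J\cdot\na v\big\}.
\]
In the sum the cross terms cancel, and the remainder carries the factor $\frac1\chi$.

This alone does not suffice, because near a singularity the remainder is unbounded, and so is the factor $\ln u$ in it. We therefore introduce a weight which behaves like $|x|^n$ near the origin. It makes all rates scale invariant, and for radial solutions it preserves the dissipative structure (Lemma \ref{lem_E}). We also truncate the entropy in a scale invariant way and insert a small power of the signal, so that the remaining errors are absorbed by bounded concave functionals of $v$ (Lemmas \ref{lem_N}, \ref{lem_H} and \ref{lem_low}). Finally, an inequality of Pohozaev type shows that the dissipation cannot be small while half of the mass lies near the origin (Lemma \ref{lem_alt}). We thus obtain a functional which is bounded from below and decreases at a fixed rate.

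\begin{theo}\label{theo1}
Let $n\ge3$ and $\tau>0$. Then there exists $\chi_\star=\chi_\star(n,\tau)>0$ with the following property. Let $S$ be given by (\ref{log}) with $\chi\ge\chi_\star$, and let $R>0$, $m>0$ and $T>0$. Then there are positive radial functions $u_0,v_0\in C^\infty(\bom)$ with $\io u_0=m$ for which the solution of (\ref{0}) blows up with $\tm<T$. Moreover, $\tm<T$ holds for all radial initial data in a neighborhood of $(u_0,v_0)$ in $C^0(\bom)\times W^{1,\infty}(\Om)$.
\end{theo}

This follows from an explicit criterion which applies to a larger class of sensitivities. Let $\omega_n$ be the area of the unit sphere in $\R^n$, and let $\Gamma(x):=\frac{|x|^{2-n}}{(n-2)\omega_n}$ be the Newtonian kernel. The criterion requires that the data resemble a point mass and its potential.

\begin{theo}\label{theo2}
Let $n\ge3$ and $\tau>0$. There exist $\chi_\star=\chi_\star(n,\tau)>0$ and $C_\star=C_\star(n,\tau)>0$, and for all $R>0$ and $\Lambda>0$ there exists $r_\star=r_\star(n,\tau,R,\Lambda)\in(0,R)$, such that the following holds. Suppose that $S\in C^\infty((0,\infty))$ and $\xi_0>0$ satisfy
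\begin{equation}\label{S}
 \xi S(\xi)\ge\chi_\star\qquad\text{and}\qquad \xi|S'(\xi)|\le S(\xi)\qquad\text{for all }\xi\ge\xi_0 .
\end{equ}
Assume (\ref{init}), let $m:=\io u_0$, and suppose that
\begin{equation}\label{c1}
 u_0\le\frac{nm}{\omega_n|x|^{n}},\qquad 2\xi_0\le v_0\le m(2\Gamma+\Lambda)\qquad\text{and}\qquad|\na v_0|\le2m|\na\Gamma|\qquad\text{a.e.~in }\Om,
\end{equation}
and that for some $r_0\in(0,r_\star]$,
\begin{equation}\label{c2}
 \int_{B_{r_0}(0)}u_0\ge\frac{99}{100}m,\qquad\text{and}\qquad
 v_0\ge\frac m2\Gamma,\quad|\na v_0-m\na\Gamma|\le\frac{m}{100}|\na\Gamma|\quad\text{a.e.~in }\Om\setminus B_{r_0}(0).
\end{equation}
Then the solution of (\ref{0}) blows up, and $\tm\le C_\star r_0^2$.
\end{theo}

In particular, no largeness assumption is needed if $S$ decays at a slower algebraic rate than in (\ref{log}).

\begin{cor}\label{cor3}
Let $n\ge3$, $\tau>0$ and $S(\xi)=\chi(c+\xi)^{-\alpha}$ with $c\ge0$. If $\alpha\in[0,1)$ and $\chi>0$, or if $\alpha=1$ and $\chi>\chi_\star(n,\tau)$, then the conclusion of Theorem \ref{theo1} holds for all $R>0$, $m>0$ and $T>0$.
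\end{cor}

For $\alpha=0$, the existence of exploding solutions with arbitrary mass is due to \cite{win2013}. By \cite{win2011}, some lower bound on $\chi$ is necessary in Theorem \ref{theo1}. We have not tried to optimize $\chi_\star$, and the exact critical value of $\chi$ remains open.

\section{Local existence and logarithmic variables}

Throughout the paper $n\ge3$, $\tau>0$ and $\Om=B_R(0)$. We first recall the local theory.

\begin{lem}\label{lem_loc}
Let $S\in C^\infty((0,\infty))$ and assume (\ref{init}). Then there exist $\tm\in(0,\infty]$ and a unique pair of positive functions
\[
 u\in C^0(\bom\times[0,\tm)),\qquad v\in\bigcap_{q>n}C^0([0,\tm);W^{1,q}(\Om)),
\]
both radial and smooth in $\bom\times(0,\tm)$, which solve (\ref{0}) classically and are such that
\[
 \text{if }\tm<\infty,\quad\text{then}\quad\limsup_{t\nearrow\tm}\|u(\cdot,t)\|_{L^\infty(\Om)}=\infty .
\]
Moreover,
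\begin{equation}\label{mass}
 \io u(\cdot,t)=\io u_0\qquad\text{and}\qquad v(\cdot,t)\ge e^{-t/\tau}\min_{\bom}v_0\qquad\text{for all }t\in(0,\tm).
\end{equation}
\end{lem}

\begin{proof}
The properties in (\ref{mass}) follow by integration and by comparison. The second one keeps $v$ away from the possible singularity of $S$ on bounded time intervals, while a bound for $u$ implies a bound for $v$ in every $W^{1,q}(\Om)$. The claim is therefore covered by the standard theory (\cite{amann}, \cite[Lemma 3.1]{BBTW}; see \cite{win2011} for (\ref{log})). Radial symmetry follows from uniqueness.
\end{proof}

Radial symmetry and conservation of mass give a pointwise bound for $v$ which does not depend on $S$.

\begin{lem}\label{lem_v}
There exists $C=C(n)>0$ such that if $v_0\le m(2\Gamma+\Lambda)$ with $m=\io u_0$, then
\[
 v(x,t)\le Cm\big(|x|^{2-n}+R^{-n}\big)+m\Lambda\qquad\text{for all }x\in\bom\setminus\{0\}\text{ and }t\in[0,\tm).
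\]
\end{lem}

\begin{proof}
Here $c_1,\dots,c_4$ depend only on $n$. By \cite[Theorem 3.2.9]{davies} for the unit ball and by scaling, the kernel of the Neumann heat semigroup $e^{\sigma\Delta}$ in $\Om$ is bounded by
\[
 c_1R^{-n}+c_1\sigma^{-n/2}e^{-|x-z|^2/(c_1\sigma)} .
\]
For every $z$, the mean of the exponential over the sphere $\{|x|=r\}$ is at most $c_2\min\{1,(\sqrt\sigma/r)^{n-1}\}$. If $f\ge0$ is radial, then so is $e^{\sigma\Delta}f$, and averaging over spheres gives
\[
 (e^{\sigma\Delta}f)(x)\le c_3\Big(R^{-n}+\min\big\{\sigma^{-n/2},\sigma^{-1/2}|x|^{1-n}\big\}\Big)\io f .
\]
The integral of this minimum over $\sigma\in(0,\infty)$ equals $(2+\frac{2}{n-2})|x|^{2-n}$. Since $\Gamma$ is superharmonic in $\R^n$ and $R^{-n}\io\Gamma\le R^{2-n}$, the kernel bound also gives $e^{\sigma\Delta}\Gamma\le c_4|x|^{2-n}$ in $\Om$. The claim now follows from (\ref{mass}) and the representation
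\[
 v(\cdot,t)=e^{-t/\tau}e^{(t/\tau)\Delta}v_0+\int_0^{t/\tau}e^{-\sigma}e^{\sigma\Delta}u(\cdot,t-\tau\sigma)\,d\sigma. \qedhere
\]
\end{proof}

From now on we let $\eps\in(0,\frac1{10}]$, and we assume (\ref{init}), (\ref{c1}), and (\ref{S}) with $\chi_\star=\frac1\eps$. The number $\eps$ will be fixed in Section \ref{sect5}. We put $T_0:=\min\{\tm,\frac\tau2\}$, so that $v\ge\xi_0$ in $\bom\times[0,T_0)$ by (\ref{mass}).

For $\rho\in(0,R)$ we introduce the variables
\[
 y:=\ln\frac{|x|}{\rho}\in I:=(-\infty,L),\quad L:=\ln\frac R\rho,\qquad s:=\frac{t}{\rho^2}\in[0,s_0),\quad s_0:=\frac{T_0}{\rho^2},
\]
and we regard
\[
 U:=\frac{\omega_n}{m}|x|^nu,\qquad V:=\frac{\omega_n}{m}|x|^{n-2}v,\qquad a:=\frac{1}{vS(v)},\qquad b:=|x|^2=\rho^2e^{2y}
\]
as functions of $(y,s)$. With $\ga:=n-2\ge1$, we also set
\[
 M:=\int_{-\infty}^yU,\qquad k:=\frac{V_y}{V},\qquad W:=\ga-k,\qquad Q:=VW=\ga V-V_y,\qquad Y:=UV .
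\]
Thus $M$ is the normalized accumulated mass, as in \cite{JL}. In terms of the radial derivative $v_r$, we have $W=-|x|v_r/v$ and $Q=-\frac{\omega_n}{m}|x|^{n-1}v_r$. In these variables (\ref{0}) takes the following form.

\begin{lem}\label{lem_sys}
Let
\begin{equation}\label{FG}
 F:=U_y-nU+\frac{UW}{a}\qquad\text{and}\qquad G:=U-Q_y-bV .
\end{equation}
Then in $I\times(0,s_0)$ we have
\begin{equation}\label{sys}
 e^{2y}M_s=F,\qquad e^{2y}U_s=F_y-2F,\qquad \tau e^{2y}V_s=G,\qquad \tau e^{2y}Q_s=nG-G_y
\end{equation}
and
\begin{equation}\label{Yy}
 Y_y=VF+(n+k)Y-\frac{YW}{a},
\end{equation}
as well as
\begin{equation}\label{a}
 0<a\le\eps,\qquad|a_y|\le2a|W|,\qquad\tau e^{2y}|a_s|\le2a\frac{|G|}{V}.
\end{equation}
Moreover, $0\le M\le1$, and at $y=L$ we have $M=1$ and $F=W=Q=0$.
\end{lem}

\begin{proof}
Since $\partial_y=|x|\partial_r$, we have
\[
 F=\frac{\omega_n}{m}|x|^{n+1}\big(u_r-uS(v)v_r\big)\qquad\text{and}\qquad G=\frac{\omega_n}{m}|x|^n(\Delta v-v+u).
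\]
As $e^{2y}\partial_s=|x|^2\partial_t$, this gives (\ref{sys}), and with (\ref{mass}) also the boundary values. The identity (\ref{Yy}) restates the definition of $F$. Finally, (\ref{S}) implies that $a\le\eps$ and $|\frac{d\ln a}{d\ln v}|\le2$, while $(\ln v)_y=-W$ and $\tau e^{2y}(\ln v)_s=G/V$.
\end{proof}

Since $u$ and $v$ are smooth and positive at the origin, $U$ and $V$ are comparable to $e^{ny}$ and $e^{\ga y}$, respectively, as $y\to-\infty$. Moreover $W=O(e^{2y})$ and $F,G=O(e^{ny})$, with the same bounds for their $y$-derivatives. All this holds locally uniformly in $s\in(0,s_0)$. Hence the integrals below converge, they may be differentiated with respect to $s$, and integrations by parts produce no contribution from $y=-\infty$.

We shall use the weight
\[
 \vp(y):=\frac{1}{1+e^{ny}},\qquad y\in\R,
\]
which satisfies
\begin{equation}\label{vp}
 n\vp+\vp_y=n\vp^2,\qquad \vp\le\min\{1,e^{-3y}\},\qquad 0\le-\vp_y\le n\min\{\vp,e^{-3|y|}\}.
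\end{equation}
\emph{In the rest of the paper, $C$ denotes positive constants which depend only on $n$ and $\tau$.} In particular, they do not depend on $\eps$, $\rho$, $R$, $\Lambda$, $S$ or the initial data. The next lemma collects what we need from Lemma \ref{lem_v}.

\begin{lem}\label{lem_w}
There exists $\rho_0=\rho_0(n,\eps,R,\Lambda)\in(0,R)$ such that if $\rho\le\rho_0$, then for all $s\in[0,s_0)$,
\begin{gather}
 L\ge2\ln\tfrac1\eps,\qquad V\le C\big(1+(\eps e^y)^{1/6}\big)\quad\text{in }I,\label{w0}\\
 \sup_I\vp^{1/2}(1+V)^3+\ii\big(|\vp_y|+e^{2y}\vp\big)(1+V)^3\le C,\label{w1}\\
 e^{2L}\vp(L)\big(1+V(L,s)\big)^3\le C\eps,\qquad\ii\vp\,(b+b^2)(1+V)^3\le\eps^2.\label{w2}
\end{gather}
\end{lem}

\begin{proof}
By Lemma \ref{lem_v} we have $V\le c_1+c_2|x|^{1/6}=c_1+c_2(\rho e^y)^{1/6}$, with $c_1=c_1(n)$ and $c_2=c_2(n,R,\Lambda)$. This gives (\ref{w0}) for small $\rho$. Consequently $(1+V)^3\le c_3(1+e^{y/2})$ with $c_3=c_3(n)$. By (\ref{vp}), this implies (\ref{w1}) and the first part of (\ref{w2}). The second part follows from (\ref{w1}) for small $\rho$, because $b+b^2\le(1+R^2)\rho^2e^{2y}$.
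\end{proof}

We assume from now on that $\rho\le\rho_0$.

\section{Estimates in terms of the dissipation rate}

All statements in this section refer to a fixed $s\in(0,s_0)$. We split $I$ into
\[
 I_+:=\{y\in I\mid Y(y,s)>\eps^2\}\qquad\text{and}\qquad I_-:=I\setminus I_+ .
\]
The quantities dissipated by our functional will be $D:=D_1+D_2+D_3$, where
\[
 D_1:=\ii\vp V^\eps G^2,\qquad D_2:=\int_{I_+}\vp\,aV^{1+\eps}\frac{F^2}{U},\qquad D_3:=\int_{I_-}\frac{\vp}{a}\,UV^{1+\eps}W^2,
\]
and
\[
 Z:=\eps\ii\vp UV^{\eps-1}+\ii\vp UV^{-1/2}+\ii\vp V^{1/2}k^2 .
\]
The first inequality uses only the equation for the signal. It controls a weighted fourth power of its gradient.

\begin{lem}\label{lem_stat}
Let $p(k):=k^2-\frac78\ga k$. Then for every Lipschitz function $\zeta:(-\infty,L]\to[0,1]$,
\begin{multline}\label{stat}
 \ii\zeta UV^{1+\eps}p(k)+\frac1C\ii\zeta V^{2+\eps}(k^2+k^4)\\
 \le C\ii\zeta V^\eps(G^2+b^2V^2)+C\int_{\{\zeta>0\}}\Big(\frac{\zeta_y^2}{\zeta}+\frac{\zeta_y^4}{\zeta^3}\Big)V^{2+\eps}+C\,\zeta V^{2+\eps}\big|_{y=L}.
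\end{multline}
\end{lem}

\begin{proof}
By (\ref{FG}) we have $U=G+bV+Q_y$, and $Q_y=V(kW-k_y)$. Let $\Pi(k):=\frac13k^3-\frac7{16}\ga k^2$, so that $\Pi'=p$. An integration by parts gives
\[
 \ii\zeta V^{1+\eps}p(k)Q_y=\ii\zeta V^{2+\eps}\big\{kWp(k)+(2+\eps)k\Pi(k)\big\}+\ii\zeta_yV^{2+\eps}\Pi(k)-\Pi(\ga)\,\zeta V^{2+\eps}\big|_{y=L}.
\]
Since $\eps\le\frac1{10}$ and $4\cdot\frac3{10}\cdot\frac78>1$, we have
\begin{align*}
 kWp(k)+(2+\eps)k\Pi(k)&=-k^2\Big\{\frac{1-\eps}{3}k^2-\Big(1-\frac{7\eps}{16}\Big)\ga k+\frac78\ga^2\Big\}\\
 &\le-k^2\Big\{\frac3{10}k^2-\ga|k|+\frac78\ga^2\Big\}\le-\frac1C(k^2+k^4).
\end{align*}
It remains to apply Young's inequality to $\ii\zeta V^{1+\eps}(G+bV)p(k)$ and to $\ii\zeta_yV^{2+\eps}\Pi(k)$, using that $p^2(k)\le C(k^2+k^4)$ and $|\Pi(k)|\le C(k^2+|k|^3)$.
\end{proof}

The choice $\zeta=\vp$ yields an estimate that will be used in almost every later step.

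\begin{cor}\label{cor_k}
We have
\begin{equation}\label{k}
 \ii\vp UV^{1+\eps}(1+k^2)+\ii\vp V^{2+\eps}(k^2+k^4)\le C(1+D).
\end{equation}
\end{cor}

\begin{proof}
For $\zeta=\vp$, the right-hand side of (\ref{stat}) is at most $C(1+D_1)$ by (\ref{vp}), (\ref{w1}) and (\ref{w2}). Moreover $p(k)\ge\frac12(k^2-\ga^2)$, and $\ii\vp UV^{1+\eps}\le C\ii U=C$ by (\ref{w1}).
\end{proof}

Because the mass is finite, the dissipation also controls large values of $Y$ pointwise.

\begin{lem}\label{lem_sup}
The function $\Theta:=a\,(Y-\eps^2)_+$ satisfies
\begin{equation}\label{sup}
 \vp V^{\eps-1}\Theta^2\le C(1+D)\qquad\text{in }I.
\end{equation}
\end{lem}

\begin{proof}
The function $f:=\vp^{1/2}V^{(\eps-1)/2}\Theta$ is Lipschitz. It vanishes on $I_-$, and hence near $y=-\infty$. On $I_+$, (\ref{Yy}) and (\ref{a}) give $|\Theta_y|\le aV|F|+CY(1+|k|)$, and $\Theta\le Y$. Therefore
\[
 |f_y|\le\vp^{1/2}V^{(1+\eps)/2}\big\{a|F|+CU(1+|k|)\big\}\qquad\text{in }I_+ .
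\]
Since $\ii U=1$ and $a\le1$, the Cauchy--Schwarz inequality and (\ref{k}) yield
\[
 \sup_If^2\le\Big(\int_{I_+}|f_y|\Big)^2\le\int_{I_+}\frac{f_y^2}{U}\le2D_2+C\ii\vp UV^{1+\eps}(1+k^2)\le C(1+D). \qedhere
\]
\end{proof}

We next show that if taxis is strong and the dissipation is moderate, then the net attractive force on the population is small.

\begin{lem}\label{lem_force}
If $\zeta\ge0$ is Lipschitz with $\zeta(L)=0$ and $\zeta+|\zeta_y|\le\vp$, then
\[
 \Big|\ii\zeta UV^{1+\eps}W\Big|\le C\eps^{1/2}(1+D).
\]
\end{lem}

\begin{proof}
Since $a\le\eps$, the contribution of $I_-$ is at most $D_3^{1/2}(\eps\ii\vp UV^{1+\eps})^{1/2}$. On $I_+$ we solve (\ref{Yy}) for $YW$ and integrate by parts to obtain
\[
 \int_{I_+}\zeta V^\eps YW=\int_{I_+}\zeta aV^{1+\eps}F+\int_{I_+}\zeta aV^\eps(n+k)Y+\ii(\zeta aV^\eps)_y\,(Y-\eps^2)_+ .
\]
In absolute value, the first term is at most $D_2^{1/2}(\eps\ii\vp UV^{1+\eps})^{1/2}$, and by (\ref{a}) the other two are at most $C\eps\ii\vp UV^{1+\eps}(1+|k|)$. The claim follows from (\ref{k}).
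\end{proof}

Since $n\ge3$, the net force on a concentrated population cannot be small if the signal is close to equilibrium. This leads to the following alternative.

\begin{lem}\label{lem_alt}
For each $z\ge1$ there exist $d\in(0,1)$ and $\eps_1>0$, depending only on $n$, $\tau$ and $z$, such that if $\eps\le\eps_1$ and $M(0,s)\ge\frac12$, then
\[
 D(s)\ge d\qquad\text{or}\qquad Z(s)\ge z .
\]
\end{lem}

\begin{proof}
Suppose that $Z<z$ and $D\le1$, and let $\theta:=(8z)^{-2}$. Since $\vp\ge\frac12$ on $(-\infty,0)$, the integral of $U$ over $\{y<0,\ V\le\theta\}$ is at most $2\theta^{1/2}Z\le\frac14$. As $M(0,s)\ge\frac12$, it follows that
\begin{equation}\label{alt1}
 \int_{-\infty}^0UV^{1+\eps}\ge\frac{\theta^2}{4}.
\end{equation}
Let $l\ge1$, assume that $\eps\le e^{-l}$, and put $\zeta(y):=\big(\min\{1,(1-\frac yl)_+\}\big)^4$. By (\ref{w0}) we have $l<L$ and $V\le C$ on $(-\infty,l]$. Moreover,
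\[
 \int_{\{\zeta>0\}}\Big(\frac{\zeta_y^2}{\zeta}+\frac{\zeta_y^4}{\zeta^3}\Big)\le\frac Cl\qquad\text{and}\qquad\zeta+|\zeta_y|\le10e^{nl}\vp .
\]
We now add the estimates of Lemmas \ref{lem_stat} and \ref{lem_force}, and use that
\[
 p(k)+\ga W=k^2-\frac{15}{8}\ga k+\ga^2\ge\frac{31}{256}\ga^2\ge\frac19 .
\]
Together with (\ref{alt1}) and (\ref{w2}), this gives
\[
 \frac{\theta^2}{36}\le\ii\zeta UV^{1+\eps}\big(p(k)+\ga W\big)\le\frac{c_1}{l}+c_1e^{nl}\big(D+\eps^{1/2}\big)
\]
with some $c_1=c_1(n,\tau)\ge1$. We fix $l:=108c_1\theta^{-2}$, $d:=\frac1le^{-nl}$ and $\eps_1:=d^2\le e^{-l}$. For $\eps\le\eps_1$ the last inequality implies $D\ge d$.
\end{proof}

\section{A quasi-energy inequality}

We now differentiate three functionals with respect to $s\in(0,s_0)$. The first is bounded and concave in the signal, and it produces the quantity $Z$. Concave powers of $v$ have been used in a similar way in \cite{win2011} and \cite{SW}.

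\begin{lem}\label{lem_N}
The function
\[
 N(s):=\ii e^{2y}\vp\,\big(V^\eps+8V^{1/2}\big)
\]
satisfies $0\le N\le C$ and $\tau N'\ge Z-C$.
\end{lem}

\begin{proof}
The bound for $N$ follows from (\ref{w1}). Let $\theta\in(0,\frac12]$. By (\ref{sys}), (\ref{FG}) and $Q(L,s)=0$,
\[
 \tau\frac{d}{ds}\ii e^{2y}\vp V^\theta=\theta\ii\vp UV^{\theta-1}-\theta\ii\vp bV^\theta+\theta\ii(\vp V^{\theta-1})_yQ .
\]
The last term equals
\[
 \theta(1-\theta)\ii\vp V^\theta k^2-\theta\ii\vp_yV^\theta k+\theta\ga\ii\vp_yV^\theta-\ga(1-\theta)\ii\vp\,(V^\theta)_y .
\]
Here $|\vp_yk|\le\frac14\vp k^2+n|\vp_y|$, and $\ii\vp(V^\theta)_y=\vp V^\theta|_{y=L}-\ii\vp_yV^\theta$. By (\ref{w1}) and (\ref{w2}) we conclude that
\[
 \tau\frac{d}{ds}\ii e^{2y}\vp V^\theta\ge\theta\ii\vp UV^{\theta-1}+\frac\theta4\ii\vp V^\theta k^2-C .
\]
We apply this with $\theta=\eps$ and with $\theta=\frac12$.
\end{proof}

The second functional is a weighted counterpart of $\frac12\io|\na v|^2-\io uv$. The leading terms caused by the weight have a favorable sign, because $n\vp+\vp_y$ is nonnegative and decreasing.

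\begin{lem}\label{lem_E}
The function
\[
 E(s):=\ii e^{2y}\vp V^\eps\Big(\frac12Q^2-MQ\Big)+\frac{\eps\ga^2}{2(2+\eps)}\ii e^{2y}\vp V^{2+\eps}-\frac{e^{2L}\vp(L)}{1+\eps}V^{1+\eps}(L,s)
\]
satisfies
\begin{equation}\label{E}
 E'\le-\frac1\tau D_1-\ii\vp V^{1+\eps}WF+C\eps(1+D+Z).
\end{equation}
\end{lem}

\begin{proof}
Let $E_1$ denote the first integral in the definition of $E$, and let $P:=M-Q$. Then $P_y=G+bV$ and $P(L,s)=1$. By (\ref{sys}),
\[
 \tau E_1'+\tau\ii\vp V^{1+\eps}WF=\ii\vp V^\eps P\,(G_y-nG)-\eps\ii\vp V^\eps W\Big(P+\frac12Q\Big)G .
\]
We integrate the term containing $G_y$ by parts and use that $k+W=\ga$. With
\[
 h:=n\vp+\vp_y+\eps\ga\vp=n\vp^2+\eps\ga\vp,
\]
the right-hand side becomes
\[
 \vp V^\eps G\big|_{y=L}-\ii\vp V^\eps P_yG-\ii hV^\eps PG-\frac\eps2\ii\vp V^{1+\eps}W^2G .
\]
The other two summands of $E$ contribute $\frac{\eps\ga^2}{2}\ii\vp V^{1+\eps}G-\vp V^\eps G|_{y=L}$ to $\tau E'$. Hence
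\begin{equation}\label{E1}
 \tau E'+\tau\ii\vp V^{1+\eps}WF+D_1=-\ii\vp bV^{1+\eps}G-\frac\eps2\ii\vp V^{1+\eps}(k^2-2\ga k)G-\ii hV^\eps PG .
\end{equation}
By the Cauchy--Schwarz inequality, (\ref{w2}) and (\ref{k}), the first two terms on the right are at most $C\eps(1+D)$.

For the third term we note that $0\le h\le2n\vp$ and $0\le-h_y\le3n|\vp_y|$. Substituting $G=P_y-bV$, we obtain
\begin{align}
 -\ii hV^\eps PG&=-\frac12hV^\eps\big|_{y=L}+\frac12\ii h_yV^\eps P^2+\frac12\ii h\,(V^\eps)_yP^2+\ii hbV^{1+\eps}P\notag\\
 &\le\frac12\ii h\,(V^\eps)_yP^2+C\eps(1+D),\label{E2}
\end{align}
where we used $P\le1+V|k|$, (\ref{w2}) and (\ref{k}).

To estimate the remaining integral we write $P=(M-\ga V)+Vk$ and introduce
\[
 \Psi(M,V):=M^2(V^\eps-1)-\frac{2\eps\ga}{1+\eps}MV^{1+\eps}+\frac{\eps\ga^2}{2+\eps}V^{2+\eps}.
\]
Since $\Psi_V=\eps V^{\eps-1}(M-\ga V)^2$ and $M_y=U$, we have
\begin{equation}\label{E3}
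 (V^\eps)_yP^2=\partial_y\big[\Psi(M,V)\big]-\Psi_MU+\eps\big\{2(M-\ga V)V^{1+\eps}k^2+V^{2+\eps}k^3\big\}.
\end{equation}
The elementary inequalities $-2\eps V^{-1/2}\le V^\eps-1\le\eps V$ show that
\[
 \Psi\le C\eps(1+V)^3\qquad\text{and}\qquad-\Psi_M\le C\eps\big(V^{-1/2}+V^{1+\eps}\big).
\]
As $h_y\le0$, (\ref{w1}) therefore gives
\[
 \ii h\,\partial_y\big[\Psi(M,V)\big]=h\Psi\big|_{y=L}-\ii h_y\Psi\le C\eps\qquad\text{and}\qquad-\ii h\Psi_MU\le C\eps(1+Z).
\]
The expression in braces in (\ref{E3}) is at most $2V^{1/2}k^2+3V^{2+\eps}(k^2+k^4)$. By (\ref{k}) it follows that $\ii h(V^\eps)_yP^2\le C\eps(1+D+Z)$. Inserting this into (\ref{E2}) and (\ref{E1}) proves (\ref{E}).
\end{proof}

The cross term in (\ref{E}) cannot be absorbed by $D$ directly. We cancel it on $I_+$ by means of a logarithmic entropy (cf.~\cite{source}).

\begin{lem}\label{lem_H}
Let $\Phi(\xi):=\int_0^\xi\ln_+\frac{\sigma}{\eps^2}\,d\sigma$ for $\xi\ge0$, where $\ln_+:=\max\{\ln,0\}$. Then
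\[
 H(s):=\ii e^{2y}\vp\,aV^\eps\Phi(Y)
\]
satisfies
\begin{equation}\label{H}
 H'\le-D_2+\int_{I_+}\vp V^{1+\eps}WF+C\eps^{1/16}(1+D+Z).
\end{equation}
\end{lem}

\begin{proof}
Let $\ell:=\ln_+(Y/\eps^2)$, so that $0\le\Phi(Y)\le Y\ell$. By (\ref{sys}), (\ref{a}) and $F(L,s)=0$,
\begin{align*}
 H'&\le\ii\vp aV^{1+\eps}\ell\,(F_y-2F)+\frac4\tau\ii\vp aV^\eps U\ell\,|G|\\
 &\le-\ii\vp aV^{1+\eps}\ell_yF+C\ii\vp aV^{1+\eps}\ell\,(1+|k|)|F|+\frac4\tau\ii\vp aV^\eps U\ell\,|G| .
\end{align*}
We have $\ell=\ell_y=0$ a.e.~on $I_-$, while $\ell_y=\frac FU+n+k-\frac Wa$ on $I_+$ by (\ref{Yy}). With
\[
 X_1:=\ii\vp a^2V^\eps U^2(1+\ell)^4\qquad\text{and}\qquad X_2:=\ii\vp aUV^{1+\eps}(1+\ell)^2(1+k^2),
\]
the Cauchy--Schwarz inequality thus gives
\begin{equation}\label{H1}
 H'\le-D_2+\int_{I_+}\vp V^{1+\eps}WF+C(D_2X_2)^{1/2}+C(D_1X_1)^{1/2}.
\end{equation}

We estimate $X_1$ and $X_2$ by means of the function $\Theta$ from Lemma \ref{lem_sup}. Since $aY\le a\eps^2+\Theta$ and $a\le\eps$, we have $Y/\eps^2\le a^{-3}(1+\Theta)$. Hence
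\[
 (1+\ell)^4\le Ca^{-1/4}(1+\Theta).
\]
Using $\Theta\le\eps^{1/2}+\eps^{-1/2}\Theta^2$, we infer that
\[
 a^2Y(1+\ell)^4\le C\eps^{3/4}(\eps^3+\Theta)(1+\Theta)\le C\eps^{1/4}(\eps+\Theta^2).
\]
By (\ref{sup}), the identity $\ii U=1$ and the definition of $Z$, this yields
\begin{equation}\label{H2}
 X_1\le C\eps^{1/4}\ii\vp UV^{\eps-1}(\eps+\Theta^2)\le C\eps^{1/4}(1+D+Z).
\end{equation}
Next, $a(1+\ell)^2\le C\eps^{1/2}(1+\Theta)$, so that
\[
 X_2\le C\eps^{1/2}\ii\vp UV^{1+\eps}(1+\Theta)+X_1^{1/2}\Big(\ii\vp V^{2+\eps}k^4\Big)^{1/2}.
\]
By (\ref{sup}) and (\ref{w1}),
\[
 \vp V^{1+\eps}\Theta\le C(1+D)^{1/2}\vp^{1/2}V^{(3+\eps)/2}\le C(1+D)^{1/2}.
\]
Together with (\ref{k}) and (\ref{H2}), this shows that $X_2\le C\eps^{1/8}(1+D+Z)$. Now (\ref{H}) follows from (\ref{H1}).
\end{proof}

On $I_-$ no cancellation is needed, because there the cross term is itself dissipative up to a small error.

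\begin{lem}\label{lem_low}
We have
\[
 -\int_{I_-}\vp V^{1+\eps}WF\le-D_3+C\eps^{1/2}(1+D+Z).
\]
\end{lem}

\begin{proof}
Let $\widehat Y:=\min\{Y,\eps^2\}$. We solve (\ref{Yy}) for $VF$ and integrate by parts, using $W(L,s)=0$. This gives
\begin{equation}\label{low1}
 -\int_{I_-}\vp V^{1+\eps}WF=-D_3+\int_{I_-}\vp UV^{1+\eps}(n+k)W+\ii\widehat Y\,(\vp V^\eps W)_y .
\end{equation}
By (\ref{k}), the second term on the right is at most
\[
 D_3^{1/2}\Big(\eps\ii\vp UV^{1+\eps}(n+k)^2\Big)^{1/2}\le C\eps^{1/2}(1+D).
\]
Since $V^\eps W=V^{\eps-1}Q$, the definition of $G$ shows that
\begin{align*}
 (\vp V^\eps W)_y&=\vp V^{\eps-1}(U-G-bV)-(1-\eps)\vp V^\eps kW+\vp_yV^\eps W\\
 &\le\vp UV^{\eps-1}+CV^{\eps-1}\big\{\vp|G|+\vp V(|k|+k^2)+|\vp_y|V\big\}.
\end{align*}
From $\widehat Y\le\eps^2$ and $\widehat Y^2\le\eps^2UV$ we obtain
\[
 \ii\vp UV^{\eps-1}\widehat Y\le\eps Z\qquad\text{and}\qquad\ii\vp V^{\eps-2}\widehat Y^2\le\eps Z .
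\]
By the Cauchy--Schwarz inequality, (\ref{k}) and (\ref{w1}), the last term in (\ref{low1}) is therefore at most
\[
 \eps Z+C(\eps Z)^{1/2}\Big\{D_1+\ii\vp V^{2+\eps}(k^2+k^4)+\ii|\vp_y|V^{2+\eps}\Big\}^{1/2}\le C\eps^{1/2}(1+D+Z). \qedhere
\]
\end{proof}

Adding the inequalities of Lemmas \ref{lem_E}, \ref{lem_H} and \ref{lem_low}, we arrive at the main estimate of this section.

\begin{cor}\label{cor_EH}
For all $s\in(0,s_0)$,
\[
 (E+H)'\le-\min\Big\{1,\frac1\tau\Big\}D+C\eps^{1/16}(1+D+Z).
\]
\end{cor}

\section{Blow-up. Proof of Theorems \ref{theo1} and \ref{theo2}}\label{sect5}

By Lemma \ref{lem_loc}, the functions $E$, $H$ and $N$ are continuous on $[0,s_0)$. We put $A:=\ii e^{2y}\vp$ and note that $A\le\frac32$ by (\ref{vp}). The next lemma says that $E+H$ is bounded from below, and that concentrated data start near its minimum.

\begin{lem}\label{lem_bd}
For all $s\in[0,s_0)$ we have
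\begin{equation}\label{lower}
 E+H\ge-\frac A2+\frac12\ii e^{2y}\vp\,(1-M^2)-C\eps .
\end{equation}
If (\ref{c2}) holds with $r_0=\frac{\rho}{100}$, then
\begin{equation}\label{upper}
 E(0)+H(0)\le-\frac A2+\frac1{32}+C\eps^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{w1}) and (\ref{w2}), the last two summands in the definition of $E$ are at most $C\eps$ in absolute value. Since $H\ge0$, $\frac12Q^2-MQ\ge-\frac12M^2$ and $V^\eps\le1+\eps V$, we obtain (\ref{lower}) from (\ref{w1}).

Now let $s=0$ and $y_0:=-\ln100$. For $y\ge y_0$, (\ref{c2}) gives $M\ge\frac{99}{100}$, $|Q-1|\le\frac1{100}$ and $V\ge\frac1{2\ga}$. For such $y$ we thus have $V^\eps\ge1-C\eps$ and
\[
 \frac12Q^2-MQ=-\frac12+\frac12(Q-1)^2+(1-M)Q\le-\frac12+\frac1{50}<0 .
\]
For $y<y_0$, (\ref{c1}) gives $|Q|\le2$, so that $\frac12Q^2-MQ\le4$, while $V^\eps\le1+C\eps$ by (\ref{w0}). Therefore
\[
 E(0)\le-\frac A2+\frac{A}{50}+\frac92\int_{-\infty}^{y_0}e^{2y}\,dy+C\eps\le-\frac A2+\frac1{32}+C\eps .
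\]
Finally, $U(\cdot,0)\le n$ by (\ref{c1}), and $\Phi(Y)\le Y(2\ln\frac1\eps+Y)$. Since $a\le\eps$, (\ref{w1}) gives $H(0)\le C\eps\ln\frac1\eps\le C\eps^{1/2}$.
\end{proof}

We can now fix the parameters and show that $E+H-\beta N$ decreases at a uniform rate for a suitable $\beta>0$.

\begin{proof}[Proof of Theorem \ref{theo2}]
Let $c_0:=\min\{1,\frac1\tau\}$. Let $c_1=c_1(n,\tau)\ge1$ be a common value of the constants $C$ in Lemma \ref{lem_N}, Corollary \ref{cor_EH} and Lemma \ref{lem_bd}. We put $z:=2c_1+4\tau$ and take $d$ and $\eps_1$ from Lemma \ref{lem_alt}. We then choose $\beta>0$ such that
\[
 \frac{\beta z}{\tau}\le c_0d\qquad\text{and}\qquad c_1\beta\le\frac1{128},
\]
and afterwards $\eps\in(0,\min\{\eps_1,\frac1{10}\}]$ such that
\[
 c_1\eps^{1/16}\le\min\Big\{\frac{c_0}{2},\ \frac{\beta}{2\tau},\ \beta,\ \frac1{128}\Big\}.
\]
All these numbers depend only on $n$ and $\tau$. With $\rho_0$ from Lemma \ref{lem_w} we define
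\[
 \chi_\star:=\frac1\eps,\qquad C_\star:=\frac{10^4}{\beta},\qquad r_\star:=\frac1{100}\min\Big\{\rho_0,\ \frac12\sqrt{\beta\tau}\Big\}.
\]
Under the hypotheses of the theorem, all preceding results apply with $\rho:=100r_0$.

Let $\F:=E+H-\beta N$. By Corollary \ref{cor_EH} and Lemma \ref{lem_N},
\[
 \F'\le-\frac{c_0}{2}D-\frac{\beta}{2\tau}Z+\frac{\beta c_1}{\tau}+\beta\qquad\text{in }(0,s_0).
\]
If $M(0,s)\ge\frac12$, then Lemma \ref{lem_alt} and the choice of $\beta$ give
\[
 \frac{c_0}{2}D+\frac{\beta}{2\tau}Z\ge\frac{\beta z}{2\tau}=\frac{\beta c_1}{\tau}+2\beta .
\]
Hence
\begin{equation}\label{dec}
 \F'(s)\le-\beta\qquad\text{for all }s\in(0,s_0)\text{ with }M(0,s)\ge\frac12 .
\end{equation}
On the other hand, Lemmas \ref{lem_N} and \ref{lem_bd} show that $\F(0)\le-\frac A2+\frac1{16}$ and
\begin{equation}\label{Flow}
 \F(s)\ge-\frac A2+\frac12\ii e^{2y}\vp\,(1-M^2)-\frac1{64}\qquad\text{for all }s\in[0,s_0).
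\end{equation}

We claim that $M(0,s)>\frac12$ for all $s\in[0,s_0)$. This is true at $s=0$ by (\ref{c2}). Suppose that there is a first $s_1\in(0,s_0)$ with $M(0,s_1)=\frac12$. Then $\F(s_1)\le\F(0)$ by (\ref{dec}). But $M(\cdot,s_1)\le\frac12\le\vp$ on $(-\infty,0)$, so (\ref{Flow}) gives
\[
 \F(s_1)\ge-\frac A2+\frac3{32}-\frac1{64}>-\frac A2+\frac1{16}\ge\F(0),
\]
which is a contradiction.

Thus (\ref{dec}) holds throughout $(0,s_0)$, and (\ref{Flow}) implies $\beta s_0\le\frac1{16}+\frac1{64}\le1$. In the original variables,
\[
 \min\Big\{\tm,\frac\tau2\Big\}=\rho^2s_0\le\frac{\rho^2}{\beta}\le\frac\tau4 .
\]
It follows that $\tm\le\rho^2/\beta=C_\star r_0^2$.
\end{proof}

It remains to exhibit data which satisfy the criterion.

\begin{proof}[Proof of Theorem \ref{theo1} and Corollary \ref{cor3}]
Take $\chi_\star$ from Theorem \ref{theo2}. In each of the cases considered, $S$ satisfies (\ref{S}) for some $\xi_0>0$. Given $R$, $m$ and $T$, we let $\Lambda:=4\xi_0/m$ and fix $r_0\in(0,r_\star]$ with $C_\star r_0^2<T$. For $\lambda>0$ we define
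\[
 u_0(x):=\frac{nm}{\omega_n}\Big(1+\frac{\lambda^2}{R^2}\Big)^{\frac n2}\frac{\lambda^2}{(\lambda^2+|x|^2)^{\frac{n+2}{2}}},\qquad
 v_0(x):=\frac{m}{(n-2)\omega_n}(\lambda^2+|x|^2)^{-\frac{n-2}{2}}+3\xi_0 .
\]
These functions are smooth, positive and radial. With $g(r):=r^2/(\lambda^2+r^2)\in[0,1)$ we have
\[
 \int_{B_r(0)}u_0=m\,\frac{g^{n/2}(r)}{g^{n/2}(R)},\qquad
 \frac{\omega_n|x|^nu_0}{nm}=\frac{(1-g(|x|))\,g^{n/2}(|x|)}{g^{n/2}(R)}\le\frac{1}{4g^{n/2}(R)},
\]
as well as
\[
 v_0=m\,g^{\frac{n-2}{2}}(|x|)\,\Gamma+3\xi_0\qquad\text{and}\qquad\na v_0=m\,g^{\frac n2}(|x|)\,\na\Gamma .
\]
In particular $\io u_0=m$. As $\lambda\searrow0$ we have $g\to1$ uniformly on $[r_0,R]$. Hence, for small $\lambda$, each inequality in (\ref{c1}) and (\ref{c2}) holds with a margin that is bounded below by a positive constant. These inequalities therefore remain valid, with the same $\Lambda$ and $r_0$ and with the respective mass in place of $m$, for all radial data sufficiently close to $(u_0,v_0)$ in $C^0(\bom)\times W^{1,\infty}(\Om)$. For all such data, Theorem \ref{theo2} gives $\tm\le C_\star r_0^2<T$.
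\end{proof}

\begin{thebibliography}{99}
\bibitem{amann}
{\sc Amann, H.:} {\it Dynamic theory of quasilinear parabolic systems III. Global existence.} Math. Z. {\bf 202}, 219--250 (1989)
\bibitem{BBTW}
{\sc Bellomo, N., Bellouquid, A., Tao, Y., Winkler, M.:} {\it Toward a mathematical theory of Keller--Segel models of pattern formation in biological tissues.} Math. Models Methods Appl. Sci. {\bf 25}, 1663--1763 (2015)
\bibitem{CL}
{\sc Cie\'slak, T., Lauren\c{c}ot, Ph.:} {\it Finite time blow-up for a one-dimensional quasilinear parabolic-parabolic chemotaxis system.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 27}, 437--446 (2010)
\bibitem{CS}
{\sc Cie\'slak, T., Stinner, C.:} {\it Finite-time blowup and global-in-time unbounded solutions to a parabolic-parabolic quasilinear Keller--Segel system in higher dimensions.} J. Differential Equations {\bf 252}, 5832--5851 (2012)
\bibitem{davies}
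{\sc Davies, E.B.:} {\it Heat Kernels and Spectral Theory.} Cambridge University Press, Cambridge, 1989
\bibitem{fujie}
{\sc Fujie, K.:} {\it Boundedness in a fully parabolic chemotaxis system with singular sensitivity.} J. Math. Anal. Appl. {\bf 424}, 675--684 (2015)
\bibitem{FS}
{\sc Fujie, K., Senba, T.:} {\it A sufficient condition of sensitivity functions for boundedness of solutions to a parabolic-parabolic chemotaxis system.} Nonlinearity {\bf 31}, 1639--1672 (2018)
\bibitem{HV}
{\sc Herrero, M.A., Vel\'azquez, J.J.L.:} {\it A blow-up mechanism for a chemotaxis model.} Ann. Scuola Norm. Sup. Pisa Cl. Sci. {\bf 24}, 633--683 (1997)
\bibitem{JL}
{\sc J\"ager, W., Luckhaus, S.:} {\it On explosions of solutions to a system of partial differential equations modelling chemotaxis.} Trans. Amer. Math. Soc. {\bf 329}, 819--824 (1992)
\bibitem{KS1}
{\sc Keller, E.F., Segel, L.A.:} {\it Initiation of slime mold aggregation viewed as an instability.} J. Theor. Biol. {\bf 26}, 399--415 (1970)
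\bibitem{KS2}
{\sc Keller, E.F., Segel, L.A.:} {\it Traveling bands of chemotactic bacteria: a theoretical analysis.} J. Theor. Biol. {\bf 30}, 235--248 (1971)
\bibitem{lankeit}
{\sc Lankeit, J.:} {\it A new approach toward boundedness in a two-dimensional parabolic chemotaxis system with singular sensitivity.} Math. Methods Appl. Sci. {\bf 39}, 394--404 (2016)
\bibitem{LW}
{\sc Lankeit, J., Winkler, M.:} {\it A generalized solution concept for the Keller--Segel system with logarithmic sensitivity: global solvability for large nonradial data.} NoDEA Nonlinear Differential Equations Appl. {\bf 24}, 49 (2017)
\bibitem{le}
{\sc Le, M.:} {\it Boundedness in a chemotaxis system with nonlinear diffusion and singular sensitivity.} Preprint, arXiv:2610.39507 (2026)
\bibitem{NS}
{\sc Nagai, T., Senba, T.:} {\it Global existence and blow-up of radial solutions to a parabolic-elliptic system of chemotaxis.} Adv. Math. Sci. Appl. {\bf 8}, 145--156 (1998)
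\bibitem{NSY}
{\sc Nagai, T., Senba, T., Yoshida, K.:} {\it Application of the Trudinger--Moser inequality to a parabolic system of chemotaxis.} Funkcial. Ekvac. {\bf 40}, 411--433 (1997)
\bibitem{SW}
{\sc Stinner, C., Winkler, M.:} {\it Global weak solutions in a chemotaxis system with large singular sensitivity.} Nonlinear Anal. Real World Appl. {\bf 12}, 3727--3740 (2011)
\bibitem{win2011}
{\sc Winkler, M.:} {\it Global solutions in a fully parabolic chemotaxis system with singular sensitivity.} Math. Methods Appl. Sci. {\bf 34}, 176--190 (2011)
\bibitem{win2013}
{\sc Winkler, M.:} {\it Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system.} J. Math. Pures Appl. {\bf 100}, 748--767 (2013)
\bibitem{win2022}
{\sc Winkler, M.:} {\it Unlimited growth in logarithmic Keller--Segel systems.} J. Differential Equations {\bf 309}, 74--97 (2022)
\bibitem{source}
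{\sc Winkler, M.:} {\it A strongly degenerate migration-consumption model in domains of arbitrary dimension.} Preprint, arXiv (December 2023)
\end{thebibliography}
\end{document}
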